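\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Invasion with long-range competition]{Invasion speed of a stochastic population with long-range competition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brownian particles in $\R^d$ branch at rate one and kill each other through a kernel $\phi/N$. This system is not monotone, and its interaction may have infinite range. We determine how much its invasion speed lags behind the deterministic value $2$ when the carrying capacity $N$ is large. If $\phi$ decays like $|x|^{-d-\alpha}$ with $0<\alpha<2$, the lag has order $(\log N)^{-\alpha}$, so that the Brunet--Derrida law fails. For $\alpha=2$ it has order $(\log N)^{-2}$, with a constant larger than $\pi^2$. For positive definite kernels we compute both constants, and the critical one is the square of a zero of a Bessel function. If $\phi=o(|x|^{-d-2})$, the lag is equivalent to $\pi^2/(\log N)^2$ in every dimension, with no condition on the Fourier transform of $\phi$.
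\end{abstract}

\maketitle

\section{Introduction}

This paper deals with a finite population of particles $x_i(t)\in\R^d$, $d\ge1$, described by the measure $\eta_t=\sum_i\delta_{x_i(t)}$. The particles follow independent Brownian motions with generator $\Delta$, and each of them splits in two at rate $1$. A particle located at $x$ dies at rate
\begin{equation}\label{eq:k}
k_t(x)=\frac1N(\phi*\eta_t)(x)=\frac1N\sum_j\phi(x-x_j(t)),
\end{equation}
where the competition kernel $\phi\geq0$ has integral one and $N$ is the carrying capacity. We want to know at what speed the population invades space, when $t\to\infty$ and $N$ is large but fixed.

This is the Brownian version of the Bolker--Pacala model of spatial ecology \cite{BP,FM,CM}. On bounded time intervals, and for initial data of size $N$, the measure $\eta_t/N$ approaches a solution of the nonlocal Fisher--KPP equation
\begin{equation}\label{eq:KPP}
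n_t=\Delta n+n(1-\phi*n),
\end{equation}
whose spreading speed is $2$ \cite{HR}. That speed is set by the region where $n$ is tiny, and there the approximation is poor. Brunet and Derrida \cite{BD} proposed to account for this by suppressing growth below the density $1/N$. They predicted that stochastic fronts of KPP type have speed
\begin{equation}\label{eq:BD}
2-\frac{\pi^2+o(1)}{(\log N)^2}.
\end{equation}
The prediction was confirmed for the local equation with a cut-off in \cite{DPK}, for branching random walks with selection by B\'erard and Gou\'er\'e \cite{BG}, and for the noisy KPP equation and its dual particle system by Mueller, Mytnik and Quastel \cite{MMQ}. These models are one-dimensional and satisfy a comparison principle.

There is no such principle for \eqref{eq:k}, since adding particles in one place lowers the population in another. Even survival is then delicate. Etheridge \cite{Et} obtained it for related models in which dispersal dominates competition. The closest result to ours is due to Maillard and Penington \cite{MP}. For the lattice version of the model and kernels with sufficiently fast exponential decay, they proved survival for large $N$, and showed that the rescaled population approaches the shape of the free branching random walk, up to an error that vanishes as $N\to\infty$. Their theorem does not give the size of this error, and it does not cover algebraic tails.

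Such tails are known to matter for \eqref{eq:KPP}. Penington \cite{Pe} and Bouin, Henderson and Ryzhik \cite{BHR} showed that, on the line, the delay of the front behind $2t$ changes from logarithmic to algebraic when $\phi$ decays more slowly than $|x|^{-3}$. The speed, however, remains $2$. We prove that in the particle system the corresponding threshold separates different laws for the speed itself: \eqref{eq:BD} holds for lighter tails, and fails for critical and heavier ones.

To do without a comparison principle, we use a scheme resembling the one by which Griette \cite{Gr} constructed measure-valued traveling waves under nonlocal competition. It has three ingredients, and needs no uniform pointwise bound on the solution. Self-competition bounds the \emph{mass}. A lower bound on the mass is converted into a pointwise lower bound. Finally, sub-solutions of an auxiliary problem are compared with the solution only where they are small, which is where the order is preserved. Here we first show that, outside a very sparse random set, a mollification of the atomic measure $\eta_t/N$ is a super-solution of a version of \eqref{eq:KPP} with a cut-off. We then apply the scheme to this differential inequality.

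Two further points need care. A crowded region ahead of the front can destroy our sub-solution, and we show that the front then gains more than it loses. Also, the upper bound on the speed needs a \emph{lower} bound on the population behind a leading particle, so that it rests on the same propagation estimates. The alternative between linear growth and nearby crowding also appears in \cite{HR,Pe,MP}. The use of a contour argument with estimates that are uniform in the past follows \cite{MP}. The marked particle of Section~\ref{ssec:upper} is the classical spine \cite{CR}.

\section{Main results and comments}

\subsection{Assumptions and basic notions}

We write $B(x,R)$ for closed balls, $\langle\eta,f\rangle=\int f\,d\eta$, and
\[
L:=\log N .
\]

\begin{assumption}[Competition kernel]\label{hyp}
The function $\phi$ is continuous and nonnegative, $\int\phi=1$ and $\phi(0)>0$. There are $\alpha\in(0,2]$ and $a\ge0$, with $a>0$ if $\alpha<2$, such that
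\[
|x|^{d+\alpha}\phi(x)\to a\qquad\text{as }|x|\to\infty .
\]
\end{assumption}

The case $\alpha=2$, $a=0$ contains all kernels with lighter tails, in particular compactly supported ones. We set
\[
\kappa:=a\int_{\{x_1>1\}}|x|^{-d-\alpha}dx .
\]
A half-space filled with density $N$ thus inflicts the death rate $(\kappa+o(1))y^{-\alpha}$ at a large distance $y$.

\begin{defn}[Principal eigenvalue]
For $\kappa\geq0$, let $\Lambda(\kappa):=\kappa$ if $\alpha<2$. If $\alpha=2$, let
\[
\Lambda(\kappa):=\inf_{0\ne w\in C_c^\infty(0,1)}\frac{\int_0^1(w'^2+\kappa s^{-2}w^2)\,ds}{\int_0^1w^2\,ds}=j_\nu^2,\qquad \nu=\sqrt{\kappa+\tfrac14},
\]
where $j_\nu$ is the first positive zero of the Bessel function $J_\nu$.
\end{defn}

For $\alpha=2$ the eigenfunction is $\sqrt s\,J_\nu(j_\nu s)$, and $\Lambda(0)=\pi^2$. In both cases $\Lambda$ is continuous and strictly increasing.

\begin{defn}[Maximal mean density]
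We define $m_\phi$ by
\[
\frac1{m_\phi}:=\liminf_{R\to\infty}\ R^d\inf_p\iint\phi(x-y)\,p(dx)p(dy),
\]
where $p$ ranges over the probability measures on $[0,R]^d$.
\end{defn}

We always have $1\le m_\phi<\infty$, and $m_\phi=1$ if $\operatorname{Re}\hat\phi\ge0$ (Lemma~\ref{lem:m}).

\subsection{Main results}

\begin{thm}[Invasion speed]\label{thm:main}
Let Assumption \ref{hyp} hold, let $\eta_0=\delta_0$ and $\eps>0$. With probability tending to one as $N\to\infty$, the following holds for all sufficiently large $t$.
\begin{enumerate}
\item[(i)] Every particle satisfies $|x_i(t)|\le\big(2-(\Lambda(\kappa)-\eps)L^{-\alpha}\big)t$.
\item[(ii)] Every $x$ with $|x|\le\big(2-(\Lambda(m_\phi\kappa)+\eps)L^{-\alpha}\big)t$ lies within distance $L^{-3}t$ of a particle.
\end{enumerate}
\end{thm}

The two bounds match when $\kappa=0$ or $m_\phi=1$. Writing $d_H$ for the Hausdorff distance, we obtain the following.

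\begin{cor}[Shape theorem with sharp correction]\label{cor:main}
Let Assumption \ref{hyp} hold and $\eta_0=\delta_0$. Suppose that $a=0$ or $\operatorname{Re}\hat\phi\ge0$, and set
\[
v_N:=\begin{cases}
2-\pi^2(\log N)^{-2}&\text{if }\phi=o(|x|^{-d-2}),\\
2-j_\nu^2(\log N)^{-2}&\text{if }\alpha=2,\ a>0,\\
2-\kappa(\log N)^{-\alpha}&\text{if }0<\alpha<2 .
\end{cases}
\]
Then, for every $\eps>0$,
\[
\lim_{N\to\infty}\PP\Big(\limsup_{t\to\infty}d_H\big(t^{-1}\supp\eta_t,\,B(0,v_N)\big)\le\eps(2-v_N)\Big)=1 .
\]
\end{cor}

For instance, the corollary covers the kernels $c(1+|x|^2)^{-(d+p)/2}$ for all $p>0$.

\begin{rem}[Scope of the results]
Under Assumption \ref{hyp}, Theorem \ref{thm:main} shows that \eqref{eq:BD} holds if and only if $a=0$, and it gives the order of the correction for every kernel. When $a>0$ and $m_\phi>1$, we only locate the constant between $\Lambda(\kappa)$ and $\Lambda(m_\phi\kappa)$. We expect it to depend then on the pattern formed behind the front. We do not prove that an exact limiting speed exists at fixed $N$.
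\end{rem}

Section \ref{sec:red} reduces the particle system to a differential inequality. Section \ref{sec:prop} studies this inequality by deterministic arguments. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Reduction to a differential inequality}\label{sec:red}

From now on Assumption \ref{hyp} holds, a number $m>m_\phi$ is fixed, and $N$ is large. Constants $C,c>0$ and thresholds on $N$ may depend on $d,\phi,m$ and on parameters fixed before $N$. They never depend on the initial configuration, which is finite but otherwise arbitrary.

We also need the process \emph{with a source} $\xi$, where $\xi$ is a given continuous path. In that process a particle is added to $\eta_t$ at the point $\xi_t$ at rate $2$, and $k_t=N^{-1}\phi*(\eta_t+\delta_{\xi_t})$. Sections \ref{sec:red} and \ref{sec:prop} apply with or without a source, uniformly in $\xi$.

\subsection{Good cylinders}

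We use the scales
\[
S=L^{10/\alpha}\geq L^5,\qquad r=L^{-d-10},\qquad\Gamma=e^{\sqrt L},\qquad\sigma=\Gamma^2/N .
\]
Note that $\Gamma$ exceeds every power of $L$, while $\Gamma=N^{o(1)}$. Let $\zeta(x)=L^d\zeta_1(Lx)$, where $\zeta_1$ is a smooth probability density supported in $B(0,1)$. Define
\[
u(t,x)=\frac1N(\zeta*\eta_t)(x),\qquad U(t,x)=\frac1r\int_t^{t+r}u(s,x)\,ds,
\]
\[
\phi_L(x)=\mathbf 1_{|x|\le S}\sup_{|y|\le2/L}\phi(x+y).
\]
By dominated convergence, $\int\phi_L\to1$. The function $U$ is smooth in $x$ and locally Lipschitz in $t$, so the linear parabolic maximum principle applies to it.

Finally, let $g$ be the probability density proportional to $(1+|x/\ell|^2)^{-(d+\alpha/2)/2}$, where the constant $\ell\ge1$ is chosen in Lemma \ref{lem:mass}. We set $\rho(t,x)=N^{-1}(g*\eta_t)(x)$.

\begin{defn}[Good cylinder]
The cylinder based at $(t_*,x_*)$ is \emph{good} if, in $[t_*,t_*+2S]\times B(x_*,20S)$,
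\begin{gather}
g*U\le m,\label{G1}\\
|u-U|\le L^{-5},\qquad k\le\phi_L*U+L^{-4},\label{G2}\\
U_t\ge\Delta U+U(1-L^{-3}-\phi_L*U)-\sigma\quad\text{a.e.}\label{G3}
\end{gather}
Otherwise it is \emph{bad}.
\end{defn}

\begin{thm}[Bad cylinders are sparse]\label{thm:good}
Let $t_*\in[\sqrt L,S]$ and let $x_1,\dots,x_n$ be at mutual distances at least $1$. The probability that the cylinders based at $(t_*,x_1),\dots,(t_*,x_n)$ are all bad is at most $e^{-n\sqrt\Gamma}$.
\end{thm}

The proof uses exponential martingales. For a bounded function $f(s,x)$ with bounded derivatives, set
\[
H_s(f)=\big\langle\eta_s,\ \partial_sf+\Delta f+|\nabla f|^2+e^f-1+k_s(e^{-f}-1)\big\rangle+2\big(e^{f(s,\xi_s)}-1\big),
\]
the last term being absent if there is no source. By It\^o's formula,
\begin{equation}\label{eq:mart}
\exp\Big(\langle\eta_s,f(s)\rangle-\langle\eta_{s_0},f(s_0)\rangle-\int_{s_0}^sH_{s'}(f)\,ds'\Big),\qquad s\ge s_0,
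\end{equation}
is a positive local martingale.

\subsection{A priori estimate on the mass}

\begin{lem}[Upper bound on the mass]\label{lem:mass}
One can choose $\ell$ so that, for all distinct $x_1,\dots,x_n\in\mathbb Z^d$ and all $t\in[\sqrt L-1,4S]$,
\[
\PP\Big(\sup_{[t,t+1/L]\times B(x_j,\sqrt d)}\rho>m\ \text{ for all }j\Big)\le e^{-cNn}.
\]
\end{lem}

\begin{proof}
Fix $m_\phi<m_1<m_2<m_3<m_4<m$. We have $|\nabla g|+|\Delta g|\le Cg/\ell$. For large $\ell$, the event in the statement therefore forces each $\rho(\cdot,x_j)$ to exceed $m_4$ during $[t,t+1/L]$.

\textbf{Step 1:} A logistic inequality.

Let $\beta>0$ and let $J\subset\{1,\dots,n\}$ be nonempty. Set
\[
G=\beta\sum_{j\in J}g(\cdot-x_j),\qquad Z=\frac{\langle\eta,G\rangle}{\beta N|J|}=\frac1{|J|}\sum_{j\in J}\rho(\cdot,x_j).
\]
Then $G\le C\beta$ and $|\nabla G|+|\Delta G|\le CG/\ell$, with $C$ independent of $\ell$ and $J$. Tile $\R^d$ by cubes $Q$ of side $R$, and keep only the competition within each cube. The definition of $m_\phi$ and the Cauchy--Schwarz inequality give
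\[
\langle\eta,Gk\rangle\ge\frac{1-o_R(1)}{Nm_\phi}\sum_Q\frac{\eta(Q)^2}{|Q|}\inf_QG
\ge\big(1-o_R(1)\big)e^{-CR/\ell}\,\frac{\langle\eta,G\rangle^2}{Nm_\phi\int G},
\]
where $o_R(1)\to0$ as $R\to\infty$. We choose $R$ large, then $\ell$ large and $\beta$ small. Since $\int G=\beta|J|$, we obtain $b\in[1,2]$ such that, for every constant $\theta\in[0,1]$,
\begin{equation}\label{eq:logistic}
H(\theta G)\le\beta N|J|\,b\,\theta Z(1-Z/m_1)+C .
\end{equation}

\textbf{Step 2:} The bound at time $t$.

Take $J=\{1,\dots,n\}$ and $\theta(s)=(1-e^{-s})^2$. Then $\theta'+b\theta\le b$ and $(\theta'+b\theta)^2\le C\theta$. The process $F=\exp(\beta Nn\theta Z)$ starts from $1$, whatever the initial configuration. By \eqref{eq:logistic}, its drift is at most
\[
F\cdot\big[\beta Nn\,Z(\theta'+b\theta-b\theta Z/m_1)+C\big].
\]
The bracket is at most $CNn$, and it is negative when $\theta Z\ge m_2$. Hence $\E F_t\le1+CNnt\,e^{\beta Nnm_2}$. Since $\theta(t)=1-o(1)$, Markov's inequality yields $\PP(Z_t>m_3)\le e^{-cNn}$.

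\textbf{Step 3:} The supremum in time.

Let $\tau_j$ be the first time after $t$ at which $\rho(\cdot,x_j)\ge m_4$. We apply \eqref{eq:logistic} between these times, with $\theta=1$ and $J=\{j:\tau_j>s\}$. It shows that
\[
\exp\Big(\beta N\sum_j\rho(s\wedge\tau_j,x_j)-CNn(s-t)\Big)
\]
is a supermartingale. Given $Z_t\le m_3$, the probability that all $\tau_j\le t+1/L$ is thus at most $\exp(-\beta Nn(m_4-m_3)+CNn/L)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:good}}

\begin{proof}
We attach to the cylinder based at $(t_*,x_*)$ two families of \emph{defects}, indexed by points of $\mathcal D=[t_*-1,t_*+2S+1]\times B(x_*,23S)$.
\begin{itemize}
\item A mass defect is the event that $\rho>m$ somewhere in $I\times B(x,\sqrt d)$. Here $x\in\mathbb Z^d$, and $I$ belongs to a fixed cover of the time range by at most $3SL$ intervals of length $1/L$.
\item A noise defect is the event that \eqref{eq:mart} reaches $e^\Gamma$ before time $s_0+1$. Here $(s_0,x)\in N^{-1}\mathbb Z^{1+d}$ and $f=\pm L^{-d-7}\zeta(x-\cdot)$.
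\end{itemize}
There are at most $N^{d+2}$ defects per cylinder.

\textbf{Step 1:} We show that a cylinder with no defect is good.

We work in $B(x_*,22S)$, where $\rho\le m$. This gives \eqref{G1}. It also gives $k\le C$, since $\phi\le Cg$, and it bounds the number of particles in a unit ball by $CN$. Hence the function
\[
A:=\Delta u+u-N^{-1}\zeta*(k\eta)
\]
satisfies $|A|\le CL^{d+2}$, and the gradients of $u$ and $A$ are at most $L^C$.

We have $|\nabla\zeta|^2+\zeta^2\le CL^{d+2}\zeta$. The absence of noise defects therefore implies, at grid points,
\[
\Big|u(s,x)-u(s_0,x)-\int_{s_0}^sA\Big|\le CL^{-5}\int_{s_0}^su+\frac{L^C\Gamma}N,\qquad s_0\le s\le s_0+1 .
\]
We subtract two such estimates, with $s_0$ the last grid time before $t$, and move $x$ off the grid. This costs at most $L^C/N$ more. Thus, for all $x$ and $t\le s\le t+r$,
\begin{equation}\label{eq:noise}
\Big|u(s,x)-u(t,x)-\int_t^sA\Big|\le CL^{-5}\int_t^su+r\sigma .
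\end{equation}
In particular $|u(s,x)-U(t,x)|\le L^{-5}$ for such $s$.

Now let $x\in B(x_*,20S)$ and $|y-x|\le1/L$. The particles within distance $S-1$ of $x$ contribute at most $(\phi_L*u)(s,x)$ to $k_s(y)$. The others, and the source, contribute at most $CS^{-\alpha/2}\rho(s,x)+C/N\le CL^{-5}$. Therefore
\[
k_s(y)\le(\phi_L*U)(t,x)+L^{-4},\qquad t\le s\le t+r,
\]
and \eqref{G2} follows. Since $U_t=(u(t+r)-u(t))/r$, the last bound and \eqref{eq:noise} give \eqref{G3}.

\textbf{Step 2:} We estimate the probability of simultaneous defects.

Select $n_1\ge cn/S^d$ of the points, at mutual distances at least $50S$. Specify one defect for each of the selected cylinders, which can be done in at most $N^{(d+2)n_1}$ ways.

Suppose that at least half of these are noise defects. The corresponding test functions have disjoint supports, so the local martingales \eqref{eq:mart} have no common jumps and zero covariations. Set each of them equal to $1$ before its starting time, and stop it when it reaches $e^\Gamma$. Their product is a positive local martingale, so these defects all occur with probability at most $e^{-\Gamma n_1/2}$.

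Otherwise, at least $n_1/(6SL)$ mass defects share the same time interval, and Lemma \ref{lem:mass} gives a smaller bound. Summing over the specifications, we obtain $N^{(d+2)n_1}e^{-\Gamma n_1/2}\le e^{-n\sqrt\Gamma}$.
\end{proof}

\section{Propagation in a good cylinder}\label{sec:prop}

In this section the cylinder based at $(t_*,x_*)$ is good. All times lie in $[t_*,t_*+2S]$. The points given in the lemmas lie in $B(x_*,10S)$, and those in Theorem \ref{thm:prop} lie in $B(x_*,5S)$. The proofs then never leave the cylinder.

The \emph{local mass} $\bar U(t,x)$ is the average of $U(t,\cdot)$ over $B(x,1)$. We call $(t,x)$ a \emph{seed} if $\bar U(t,x)\ge\Gamma\sigma$. A seed requires only $N^{o(1)}$ particles.

\begin{thm}[Propagation of seeds]\label{thm:prop}
Let $\eps,h\in(0,1)$ and
\begin{equation}\label{eq:v}
v=2-(\Lambda(m\kappa)+4\eps)L^{-\alpha}.
\end{equation}
There are $K,c>0$ such that the following holds for every seed $(t_0,x_0)$.
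\begin{enumerate}
\item[(i)] If $\tau\ge|x-x_0|/v+hL$, then $(t_0+\tau,x)$ is a seed.
\item[(ii)] If $KL\le\tau\le L^{1+3\alpha/4}$ and $|x-x_0|\le2\tau-(1+h)L$, then $U(t_0+\tau,x)\ge c$.
\end{enumerate}
\end{thm}

\subsection{Estimates on the local mass}

From \eqref{G1} we get, for all $R\geq0$,
\begin{equation}\label{eq:tail}
\bar U\le C,\qquad\int_{|x'-x|\ge R}\phi_L(x-x')U(t,x')\,dx'\le C(1+R)^{-\alpha}.
\end{equation}
Strong competition must therefore come from nearby. More precisely, for each $\delta>0$ there are $C_\delta,c_\delta>0$ such that
\begin{equation}\label{eq:near}
(\phi_L*U)(t,x)\ge\delta\quad\Longrightarrow\quad\bar U(t,x')\ge c_\delta\ \text{ for some }x'\in B(x,C_\delta).
\end{equation}
Moreover, if $Q$ is a cube whose side is a fixed multiple of $L$, integrating \eqref{G1} over the $\sqrt L$-neighborhood of $Q$ gives
\begin{equation}\label{eq:mean}
\int_QU(t,x)\,dx\le(m+o(1))|Q| .
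\end{equation}

The next lemma is our counterpart of the integral--infimum comparison in \cite{Gr}.

\begin{lem}[From the mass to a pointwise bound]\label{lem:harnack}
For $R\ge1$ there is $c_R>0$ such that $U(t',x')\ge c_R\bar U(t,x)-R\sigma$ whenever $1\le t'-t\le R$ and $|x'-x|\le R$.
\end{lem}

\begin{proof}
By \eqref{G3} and \eqref{eq:tail}, $U_t\ge\Delta U-CU-\sigma$. It suffices to apply Duhamel's formula with the Dirichlet heat kernel of $B(x,R+2)$.
\end{proof}

\begin{lem}[Linear growth up to saturation]\label{lem:growth}
For $\delta\in(0,1)$ there are $T_0,c>0$ with the following property. Let $\tau\ge T_0$, $|x'-x|\le3\tau$ and $\Gamma\sigma\le\mu\le\min\{c,\bar U(t,x)\}$. Suppose that
\[
\mu':=\mu\exp\Big((1-\delta)\tau-\frac{|x'-x|^2}{4\tau}\Big)\ge\Gamma\sigma .
\]
Then $U(t+\tau,\cdot)\ge\min\{c,\mu'\}$ on $B(x',1)$.
\end{lem}

\begin{proof}
\textbf{Step 1:} One time step.

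Let $T\in[T_0,2T_0]$, $|w|\le3$ and $q=e^{(1-\delta-|w|^2/4)T}$. We claim that, for every seed $(t,x)$,
\begin{equation}\label{eq:step}
U(t+T,\cdot)\ge\min\{c,\,q\bar U(t,x)\}\quad\text{on }B(x+Tw,1).
\end{equation}
Choose $R_0=R_0(T_0)$ so that the Dirichlet heat kernel of $B(x,R_0)$ at time $T-1$ is at least half the Gaussian kernel between points of $B(x,6T_0+1)$.

Suppose first that $\phi_L*U\le\delta/4$ on $[t,t+T-1]\times B(x,R_0)$. There, $U_t\ge\Delta U+(1-\delta/2)U-\sigma$. We use Duhamel's formula, followed by Lemma \ref{lem:harnack} with $R=1$. On $B(x+Tw,1)$ this gives
\[
U(t+T,\cdot)\ge c'T^{-d/2}e^{\delta T/2}\,q\,\bar U(t,x)-C(T_0)\sigma,
\]
with $c'$ independent of $T_0$. For $T_0$ large this implies \eqref{eq:step}, because $\bar U(t,x)\ge\Gamma\sigma$.

In the opposite case, \eqref{eq:near} provides a local mass at least $c_{\delta/4}$, at bounded distance from $x$ and at a time in $[t,t+T-1]$. Lemma \ref{lem:harnack} then gives $U(t+T,\cdot)\ge c$ on $B(x+Tw,1)$.

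\textbf{Step 2:} Iteration.

Write $\tau=nT$ with $T\in[T_0,2T_0]$, and let $w=(x'-x)/\tau$. The sequence $\mu q^j$, $0\le j\le n$, is monotone and both of its ends are at least $\Gamma\sigma$. By induction, \eqref{eq:step} gives $U(t+jT,\cdot)\ge\min\{c,\mu q^j\}$ on $B(x+jTw,1)$ for $1\le j\le n$.
\end{proof}

\subsection{Comparison with a small sub-solution}

\begin{lem}[The sub-solution persists or the front gains]\label{lem:alt}
Let $v$ be given by \eqref{eq:v}. For every sufficiently small $\beta>0$ there is $K$ with the following property. Let $(t_0,x_0)$ be a seed, $\ee$ a unit vector, and $T\ge KL$ with $t_0+T+KL\le t_*+2S$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] The point $\big(t_0+T,\ x_0+(vT-\frac74\beta L)\ee\big)$ is a seed.
\item[(b)] There is a seed $(t_0+\tau,x)$ with $KL\le\tau\le T+KL$ and
\[
(x-x_0)\cdot\ee\ge v\tau+\beta L/8,\qquad|x-x_0-v\tau\ee|\le KL .
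\]
\end{enumerate}
\end{lem}

\begin{proof}
We translate $(t_0,x_0)$ to the origin and use the moving coordinates
\[
X(t,x)=\frac{x-vt\ee}L+\Big(1-\frac\beta4\Big)\ee,\qquad s=X\cdot\ee .
\]
Let $V(s)=m\kappa s^{-\alpha}$. Lemma \ref{lem:profile} provides a smooth bounded domain $D\subset\{\beta<s<1-\beta\}$ containing $(1-2\beta)\ee$. It also provides a function $\Psi$, with $0<\Psi\le1$ in $D$ and $\Psi=0$ on $\partial D$, such that
\begin{equation}\label{eq:Psi}
L^{-2}\Delta\Psi+L^{-\alpha}\big(\Lambda(m\kappa)+\eps-V\big)\Psi\ge cL^{-2}\quad\text{in }D .
\end{equation}

\textbf{Step 1:} We construct the sub-solution.

Let $E=\exp(-\beta L/2-vLs/2)$ and $\omega=E\,\Psi(X)$. For $X\in D$ we have $N^{-1+\beta/2}\le E\le N^{-\beta/2}$, and
\[
\omega_t-\Delta\omega=\frac{v^2}4\omega-L^{-2}E\,(\Delta\Psi)(X).
\]
Since $1-v^2/4\ge(\Lambda(m\kappa)+3\eps)L^{-\alpha}$, inequality \eqref{eq:Psi} yields
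\begin{equation}\label{eq:sub}
\omega_t-\Delta\omega-\big(1-(V+2\eps)L^{-\alpha}\big)\omega\le-cL^{-2}E\le-\sigma .
\end{equation}

\textbf{Step 2:} We show that $U\ge\omega$ at time $KL$.

Apply Lemma \ref{lem:growth} to the seed, with $\mu=\Gamma\sigma$, $\tau=KL$ and $\delta=\beta/(16K)$. If $X(KL,x)\in D$ and $K$ is large in terms of $D$ and $\beta$, then
\[
(1-\delta)\tau-\frac{|x|^2}{4\tau}\ge\frac v2L\Big(1-\frac\beta4-s\Big)-\frac{\beta L}8>0 .
\]
As $\Gamma\sigma\ge e^{-L}$ and $v\to2$, we obtain $\mu'\ge E$. Hence $U(KL,x)\ge\omega(KL,x)$.

\textbf{Step 3:} The case where the region ahead stays sparse.

Let $M$ be a large constant. Suppose that
\begin{equation}\label{eq:sparse}
\bar U(t,x')\le L^{-3}\quad\text{whenever }KL\le t\le T,\ \ X'\cdot\ee\ge0,\ \ |X'|\le M,
\end{equation}
where $X'=X(t,x')$. For $X(t,x)\in D$, we split the integral $(\phi_L*U)(t,x)$ into three parts.

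The region $|X'|>M$ contributes at most $\eps L^{-\alpha}/2$ by \eqref{eq:tail}, provided $M$ is large in terms of $D$ and $\eps$. The region in \eqref{eq:sparse} contributes $O(L^{-3})$. In the remaining region $|x-x'|\ge\beta L$, so that $\phi_L(x-x')\le(a+o(1))|x-x'|^{-d-\alpha}$. By \eqref{eq:mean} and Riemann sums, its contribution is at most
\[
\Big(ma\int_{\{X'\cdot\ee<0\}}|X-X'|^{-d-\alpha}dX'+o(1)\Big)L^{-\alpha}=(V(s)+o(1))L^{-\alpha},
\]
uniformly in $X\in D$. Consequently
\[
U_t\ge\Delta U+\big(1-(V+2\eps)L^{-\alpha}\big)U-\sigma\qquad\text{for }KL\le t\le T,\ X\in D .
\]
By \eqref{eq:sub}, Step 2 and the linear maximum principle, $U\ge\omega$ up to time $T$. Evaluating near $X=(1-2\beta)\ee$ gives (a).

\textbf{Step 4:} The case where \eqref{eq:sparse} fails at some $(t',x')$.

We have $x'\cdot\ee\ge vt'-(1-\beta/4)L$. Set $x=x'+(2K+1-\beta/8)L\ee$. Apply Lemma \ref{lem:growth} from $(t',x')$ to $(t'+KL,x)$, with $\mu=L^{-3}$ and the same $\delta$. If $K\ge8/\beta$, then
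\[
\mu'\ge L^{-3}\exp\Big(-\Big(1-\frac\beta8\Big)L-\frac L{4K}-\frac{\beta L}{16}\Big)\ge L^{-3}N^{-1+\beta/32}\ge\Gamma\sigma .
\]
Thus $(t'+KL,x)$ is a seed. It satisfies (b) if $K\ge M+3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prop}]
\textbf{Step 1:} Item (i).

Take $\beta\le h/2$ small and $K$ as in Lemma \ref{lem:alt}. Choose $K'>3K$ with $K^2/(2(K'-3K))\le\beta/8$. We construct seeds $(t_n,x_n)$ and write $R_n=|x-x_n|$. As long as $R_n>(K'+2K)L$, we apply Lemma \ref{lem:alt} at $(t_n,x_n)$ with
\[
\ee=(x-x_n)/R_n,\qquad T=(R_n-K'L)/v,
\]
and we call $(t_{n+1},x_{n+1})$ the resulting seed.

In case (b), let $p=(x_{n+1}-x_n)\cdot\ee$. Then $R_n-p\ge(K'-3K)L$, and the transverse displacement is at most $KL$. Hence
\[
R_{n+1}\le R_n-p+\frac{K^2L}{2(K'-3K)}\le R_n-v(t_{n+1}-t_n).
\]
So $t_n+R_n/v$ does not increase, while $t_n$ increases by at least $KL$. In case (a), $t_n+R_n/v$ increases by at most $\beta L$, and the construction stops.

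After finitely many steps we thus reach a seed with
\[
R_n\le(K'+2K)L,\qquad t_0+\tau-t_n\ge R_n/2+hL/2 .
\]
The speed needed to go from $(t_n,x_n)$ to $(t_0+\tau,x)$ is at most a constant smaller than $2$. Lemma \ref{lem:growth}, with $\mu=\Gamma\sigma$ and $\delta$ small, concludes.

\textbf{Step 2:} Item (ii).

Let $K_1=8/h$ and $\tau\ge2K_1L$. Let $x_1$ be the point of the segment $[x_0,x]$ with
\[
|x-x_1|=\min\{|x-x_0|,\ (2K_1-1-h/2)L\}.
\]
Then $|x_1-x_0|\le2(\tau-K_1L)-hL/2$. Since $(2-v)\tau=o(L)$, item (i) with $h/5$ in place of $h$ shows that $(t_0+\tau-K_1L,x_1)$ is a seed. We apply Lemma \ref{lem:growth} during the remaining time $K_1L$, with $\mu=\Gamma\sigma$ and $\delta=h/(8K_1)$. The exponent is at least $(1+h/4)L$, so $\mu'\ge1$ and $U(t_0+\tau,x)\ge c$.
\end{proof}

\subsection{Competition exerted by an occupied region}

The constant $c$ in Theorem \ref{thm:prop} may be small. Nevertheless, a large region where $U\ge c$ has mean density at least $1-o(1)$, whatever the kernel. This gives the next estimate.

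\begin{lem}[Lower bound on the death rate]\label{lem:kill}
Let $q,\eps>0$ and let $\ee$ be a unit vector. There are $h>0$ and a compact set $\mathcal H\subset\{X\cdot\ee<-q\}$ such that the following holds for each fixed $c>0$. If $I$ is a time interval with $|I|\ge\sqrt L$ and $U\ge c$ on $I\times(x_1+L\mathcal H)$, then
\[
\int_I\ \inf_{B(x_1,hL)}k_t\ dt\ge(\kappa q^{-\alpha}-\eps)L^{-\alpha}|I| .
\]
\end{lem}

\begin{proof}
We may assume $a>0$. Choose $h\in(0,q/4)$ and a smooth $\psi\ge0$ with compact support $\mathcal H\subset\{X\cdot\ee<-q\}$ such that
\[
\int\psi\ge\kappa q^{-\alpha}-\frac\eps2,\qquad\psi(X)\le(1-h)\,a\,|X-X'|^{-d-\alpha}\ \text{ for }|X'|\le2h .
\]
Let $\psi_L=\psi((\cdot-x_1)/L)$. By Assumption \ref{hyp}, $k_t\ge L^{-d-\alpha}\int\psi_L\,u(t,\cdot)$ on $B(x_1,hL)$.

On $I\times\supp\psi_L$, dividing \eqref{G3} by $U$ gives
\[
(\log U)_t\ge\Delta\log U+1-\phi_L*U-o(1),\qquad|\log U|\le C+U .
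\]
We multiply by $\psi_L$ and integrate. By \eqref{eq:tail}, the time derivative contributes $O(L^d)$ and the Laplacian $O(|I|L^{d-2})$. Hence
\[
\int_I\!\int\psi_L\,(\phi_L*U)\ge|I|L^d\Big(\int\psi-o(1)\Big).
\]
Splitting the convolution at distance $\sqrt L$, and using \eqref{eq:tail} and $\int\phi_L\to1$, we find $\int\psi_L(\phi_L*U)\le\int\psi_LU+o(L^d)$. Finally, \eqref{G2} allows us to replace $U$ by $u$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Lower bound on the speed}

\begin{proof}[Proof of item (ii)]
Let $v$ be given by \eqref{eq:v}. Since $m>m_\phi$ and $\eps$ are arbitrary and $\Lambda$ is continuous, it suffices to treat the ball $B(0,vt)$. Set $t_j=L/4+jS$.

\textbf{Step 1:} The first seed.

Couple the process with a branching Brownian motion without deaths, whose population size $n_t$ satisfies $\E n_t^2\le2e^{2t}$. A death occurs before time $t_0+1$ with probability at most $CN^{-1}\int_0^{t_0+1}\E n_t^2\,dt\le CN^{-1/2}$. With probability tending to one, $n_{t_0}\ge N^{1/5}$ and no particle leaves $B(0,L)$ before time $t_0+1$. On these events there is a seed $(t_0,x_0)$ with $|x_0|\le L+2$.

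\textbf{Step 2:} Open paths carry the population.

Fix $w\in B(0,v-4L/S)$ and a unit vector $\ee$. For integers $0\le i\le j$, let $x_{j,i}=jSw+i\ee$. Call the site $(j,i)$ \emph{open} if the cylinder based at $(t_j,x_{j,i})$ is good.

Suppose that $(j,i)$ is open and that, at time $t_j$, there is a seed within distance $L+2$ of $x_{j,i}$. By Theorem \ref{thm:prop}(i), both $(t_{j+1},x_{j+1,i})$ and $(t_{j+1},x_{j+1,i+1})$ are seeds. By Lemma \ref{lem:growth} and \eqref{G2}, we also have $u(t,x_{j,i})>0$ for all $t\in[t_{j+1},t_{j+2}]$. Therefore, if the first seed exists and an infinite oriented path of open sites starts from $(0,0)$, then
\begin{equation}\label{eq:ray}
\operatorname{dist}(tw,\supp\eta_t)\le t/S+6S\qquad\text{for all }t\ge t_1 .
\end{equation}

\textbf{Step 3:} The contour argument.

Among any $n$ sites, at least $n/3$ have their levels $j$ in the same class modulo $3$. The state of a site of level $j$ is known at time $t_{j+2}+1<t_{j+3}-\sqrt L$. We apply Theorem \ref{thm:good} level by level, using the Markov property at the times $t_j-\sqrt L$. The $n$ sites are thus all closed with probability at most $p^n$, where $p=e^{-\sqrt\Gamma/3}$.

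If there is no infinite open path, the cluster of the origin is enclosed by a contour. There are at most $3^n$ contours of length $n$, and each of them requires a specified set of at least $n/8$ sites to be closed; see \cite[Section 10]{Du}. This has probability at most $\sum_{n\ge1}3^np^{n/8}\le Cp^{1/8}$.

We now let $w$ range over an $(L/S)$-net of $B(0,v-4L/S)$ with at most $CS^d$ points. With probability tending to one, \eqref{eq:ray} holds for all these $w$. As $L/S\le L^{-4}$, item (ii) follows.
\end{proof}

\subsection{Upper bound on the speed}\label{ssec:upper}

Fix a unit vector $\ee$. All estimates below are uniform in $\ee$. For $\lambda>0$, let $\E^\lambda$ refer to the process whose source $\xi$ is a Brownian motion with generator $\Delta$ and drift $2\lambda\ee$.

\begin{lem}[Marked particle]\label{lem:spine}
Suppose that, for some $T_*,\chi>0$ and every initial configuration,
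\begin{equation}\label{eq:rate}
\E^\lambda\exp\Big(-\int_0^{T_*}k_t(\xi_t)\,dt\Big)\le e^{-\chi T_*}.
\end{equation}
Then the process without source, started from $\delta_0$, almost surely satisfies
\[
\limsup_{t\to\infty}\ \max_i\frac{x_i(t)\cdot\ee}t\le2+\frac{(1-\lambda)^2-\chi}\lambda .
\]
\end{lem}

\begin{proof}
Apply the generator of the original process to $\sum_iF(x_i,\eta-\delta_{x_i})$. In the term of index $i$, write $(x,\eta')=(x_i,\eta-\delta_{x_i})$. The branching and the death of particle $i$ contribute
\[
2\big[F(x,\eta'+\delta_x)-F(x,\eta')\big]+(1-k(x))F(x,\eta').
\]
The other contributions describe the Brownian motion of $x$, and the evolution of $\eta'$ with $x$ as an extra competitor. We recognize the generator of the process with a Brownian source, plus the potential $1-k(x)$. The Feynman--Kac and Girsanov formulas give
\[
\E\sum_ie^{\lambda x_i(t)\cdot\ee}=e^{(1+\lambda^2)t}\,\E^\lambda\exp\Big(-\int_0^tk_s(\xi_s)\,ds\Big),
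\]
where on the right the source starts alone at the origin. By \eqref{eq:rate} and the Markov property, this is at most $e^{\chi T_*}e^{(1+\lambda^2-\chi)t}$.

On a unit time interval the process is dominated by a branching Brownian motion without deaths. The same bound, up to a constant, therefore holds for $\E\sup_{t\le s\le t+1}\max_ie^{\lambda x_i(s)\cdot\ee}$. We conclude by Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

To prove \eqref{eq:rate}, we show that the source builds behind itself the population that kills it.

\begin{lem}[The source produces seeds]\label{lem:seed}
Let $h\in(0,1)$ and $t\geq0$. Let $\xi$ be a path with $|\xi_s-\xi_t|\le10hL$ for $s\in[t,t+2hL]$, and set $\mathcal Z=[t,t+2hL]\times B(\xi_t,40\sqrt d\,hL)$. Suppose that $\mathcal Z\subset[t_*,t_*+2S]\times B(x_*,5S)$. Then the probability that the cylinder based at $(t_*,x_*)$ is good and that $\mathcal Z$ contains no seed is at most $Ce^{-cL}$.
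\end{lem}

\begin{proof}
Let $\psi(x)=\prod_{j=1}^d\cos^3\big((x-\xi_t)_j/(20hL)\big)$ on the cube where all the arguments lie in $[-\pi/2,\pi/2]$, and $\psi=0$ elsewhere. Then $\psi$ is $C^2$, $\Delta\psi\ge-o(1)\psi$, $|\nabla\psi|^2\le o(1)\psi$, and $\psi(\xi_s)\ge c$. Let
\[
\theta(s)=\theta_0\exp\big(-\tfrac14(s-t-hL)_+\big)
\]
with $\theta_0$ small. As long as $k\le1/2$ on $\supp\psi$, each particle contributes at most
\[
\theta\psi\,\big(\tfrac14-1+\tfrac12+C\theta_0+o(1)\big)\le0
\]
to $H_s(-\theta\psi)$. The source contributes a nonpositive term, which is at most $-c$ for $s\le t+hL$. So
\[
\exp\big(-\theta(s)\langle\eta_s,\psi\rangle+c\min\{s-t,hL\}\big)
\]
is a supermartingale until $k$ exceeds $1/2$ somewhere on $\supp\psi$.

By optional stopping, outside an event of probability $Ce^{-cL}$, one of two things happens. Either $k>1/2$ somewhere in $[t,t+2hL]\times\supp\psi$, or $\langle\eta_s,\psi\rangle\ge e^{hL/5}$ for all $s\in[t+2hL-1,t+2hL]$. In the first case, \eqref{G2} and \eqref{eq:near} give a seed in $\mathcal Z$. In the second case, some unit ball carries a local mass at least $cL^{-d}e^{hL/5}/N\ge\Gamma\sigma$ at time $t+2hL-1$.
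\end{proof}

\begin{proof}[Proof of item (i)]
We check \eqref{eq:rate}, and may assume $\xi_0=0$. By Theorem \ref{thm:good}, conditionally on $\xi$, the cylinder based at $(\sqrt L,0)$ is good with probability at least $1-e^{-\sqrt\Gamma}$. We work in this cylinder.

\textbf{Step 1:} The case $\alpha<2$.

Take $\lambda=1$. Let $h$ and $\mathcal H$ be given by Lemma \ref{lem:kill} with $q=1$, and choose $h_1\in(0,1)$ with $\mathcal H\subset\{X\cdot\ee\le-1-3h_1\}$. Let $h_2$ be much smaller than $h$ and $h_1$, and let $T$ be a large constant. Outside an event of probability $Ce^{-cL}$, we have
\[
\sup_{t\le TL}|\xi_t-2t\ee|\le h_2L,
\]
and Lemma \ref{lem:seed}, used on $[h_2L,3h_2L]$, gives a seed $(t_0,x_0)$ with $t_0+|x_0|\le Ch_2L$.

Let $I=[t',t'+\sqrt L]\subset[K'L,TL]$, where $K'$ is large and independent of $T$. For $t\in I$ and $x\in2t'\ee+L\mathcal H$,
\[
|x-x_0|\le2t'-(1+3h_1)L+\frac{CL}{K'}+|x_0|\le2(t-t_0)-(1+h_1)L .
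\]
Theorem \ref{thm:prop}(ii) gives $U\ge c$ at all these points. Lemma \ref{lem:kill} then yields $\int_Ik_t(\xi_t)\,dt\ge(\kappa-\eps)L^{-\alpha}|I|$. Summing over disjoint intervals $I$, we obtain, for $T$ and then $N$ large,
\[
\E^1e^{-\int_0^{TL}k_t(\xi_t)dt}\le Ce^{-cL}+e^{-(\kappa-\eps)(T-K'-1)L^{1-\alpha}}\le e^{-(\kappa-2\eps)TL^{1-\alpha}} .
\]
By Lemma \ref{lem:spine}, the speed in direction $\ee$ is at most $2-(\kappa-2\eps)L^{-\alpha}$.

\textbf{Step 2:} The case $\alpha=2$: reduction to a Brownian functional.

Take $\lambda=1-\gamma/L$ and $T_*=TL^2$, where $\gamma$ and $T$ are constants chosen in Step 3. Write
\[
\xi_{L^2t}=2L^2t\,\ee+LW_t .
\]
The process $W$ has generator $\Delta$ and drift $-2\gamma\ee$, so its law does not depend on $N$. Let $Y=W\cdot\ee$ and $R_t=\max_{s\le t}Y_s-Y_t$. We claim that, along any sequence of initial configurations,
\begin{equation}\label{eq:limit}
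\limsup_{N\to\infty}\E^\lambda e^{-\int_0^{TL^2}k_t(\xi_t)dt}\le\E\Big[\exp\Big(-\int_0^T\frac{\kappa\,dt}{(1-R_t)^2}\Big);\ \max_{[0,T]}R<1\Big].
\end{equation}

Condition on the continuous path $W$. Let $t\in(0,T)$, let $q>1-R_t$ be a real number, and let $\mathcal H\subset\{X\cdot\ee<-q\}$ be compact. There are $s\in(0,t)$ and $h_1\in(0,1)$ such that $Y_s-Y_t+q>1+3h_1$. By Lemma \ref{lem:seed}, with conditional probability tending to one, there is a seed $(t_0,x_0)$ with
\[
2|t_0-L^2s|+|x_0-\xi_{L^2s}|\le h_1L .
\]
Let $t'$ belong to a small fixed neighborhood of $t$, and let $x\in\xi_{L^2t'}+L\mathcal H$. The component of $x-x_0$ along $\ee$ has order $L^2$, and its transverse component is $O(L)$. Therefore
\[
|x-x_0|=(x-x_0)\cdot\ee+O(1)\le2(L^2t'-t_0)-(1+h_1)L .
\]
Theorem \ref{thm:prop}(ii) shows that, simultaneously for all such $t'$,
\begin{equation}\label{eq:filled}
U\ge c\quad\text{on }[L^2t',L^2t'+\sqrt L]\times(\xi_{L^2t'}+L\mathcal H).
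\end{equation}

Suppose that $\max_{[0,T]}R>1$. We choose $t$ with $R_t>1$, then $q<0$, and for $\mathcal H$ a small ball around the origin. By \eqref{eq:filled}, \eqref{G2} and $\phi(0)>0$, the death rate at the source is bounded below during a time of order $L^2$. The conditional expectation in \eqref{eq:limit} thus tends to $0$.

Suppose that $\max_{[0,T]}R<1$. For each $t$ we take $q$ slightly larger than $1-R_t$, and $\mathcal H$ from Lemma \ref{lem:kill}. That lemma applies on each time interval in \eqref{eq:filled}, because the source moves by $o(L)$ during it. Covering compact subintervals of $(0,T)$ by finitely many of the neighborhoods, we find, for every $\delta>0$,
\[
\int_0^{TL^2}k_t(\xi_t)\,dt\ge\int_0^T\frac{\kappa\,dt}{(1-R_t)^2}-\delta
\]
with conditional probability tending to one. The event $\max_{[0,T]}R=1$ is negligible, so \eqref{eq:limit} follows from Fatou's lemma.

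\textbf{Step 3:} The case $\alpha=2$: we estimate the functional.

Let $\Lambda_\eps=j_\nu^2/(1+2\eps)^2$ and
\[
w(s)=\sqrt{s+\eps}\ J_\nu\big(\sqrt{\Lambda_\eps}\,(s+\eps)\big),\qquad f(y)=e^{-\gamma y}w(1-y).
\]
Then $w>0$ on $[0,1]$ and $w''=(\kappa(s+\eps)^{-2}-\Lambda_\eps)w$. Fix $\gamma\ge|w'(1)|/w(1)$. We have
\[
f'(0)\le0,\qquad f''+2\gamma f'\le\Big(\frac\kappa{(1-y)^2}-\gamma^2-\Lambda_\eps\Big)f\quad\text{on }[0,1).
\]
The process $R$ has generator $\partial_y^2+2\gamma\partial_y$ and is reflected at $0$. Hence, until $R$ hits $1$,
\[
f(R_t)\exp\Big((\gamma^2+\Lambda_\eps)t-\int_0^t\frac{\kappa\,ds}{(1-R_s)^2}\Big)
\]
is a supermartingale. The right-hand side of \eqref{eq:limit} is thus at most $Ce^{-(\gamma^2+\Lambda_\eps)T}$, with $C=f(0)/\min_{[0,1]}f$. For $T$ and then $N$ large, \eqref{eq:rate} holds with $\chi=(\gamma^2+\Lambda_\eps-\eps)L^{-2}$. Since $(1-\lambda)^2=\gamma^2L^{-2}$, Lemma \ref{lem:spine} bounds the speed in direction $\ee$ by $2-(\Lambda_\eps-\eps)L^{-2}$.

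\textbf{Step 4:} Conclusion.

In both cases the bound holds almost surely for a countable dense set of directions, and hence for $\limsup_{t\to\infty}\max_i|x_i(t)|/t$. Since $\eps$ is arbitrarily small, item (i) follows. Theorem \ref{thm:main} is proved.
\end{proof}

\appendix
\section{Two elementary lemmas}

\begin{lem}[On the maximal mean density]\label{lem:m}
We have $1\le m_\phi<\infty$. If $\operatorname{Re}\hat\phi\ge0$, then $m_\phi=1$.
\end{lem}

\begin{proof}
Write $\mathcal E(p)=\iint\phi(x-y)\,p(dx)p(dy)$. The uniform probability on $[0,R]^d$ satisfies $\mathcal E(p)\le R^{-d}$, so $m_\phi\ge1$. Next, cut $[0,R]^d$ into $O(R^d)$ cells so small that $\phi(x-y)\ge\phi(0)/2$ for $x,y$ in the same cell. The Cauchy--Schwarz inequality gives $\mathcal E(p)\ge cR^{-d}$ for every $p$, so $m_\phi<\infty$.

If $\operatorname{Re}\hat\phi\ge0$, the even part $\phi_s$ of $\phi$ is positive definite. With $Q=[-\sqrt R,R+\sqrt R]^d$, the Cauchy--Schwarz inequality for this kernel gives
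\[
\Big(\int(\phi_s*\mathbf 1_Q)\,dp\Big)^2\le\mathcal E(p)\,|Q| .
\]
The left-hand side tends to $1$ uniformly in $p$, and $|Q|\sim R^d$. Hence $m_\phi\le1$.
\end{proof}

\begin{lem}[Profile of the sub-solution]\label{lem:profile}
Let $\eps>0$, $s=X\cdot\ee$ and $V=m\kappa s^{-\alpha}$. For every small $\beta>0$ there is a smooth bounded domain $D\subset\{\beta<s<1-\beta\}$ containing $X_0=(1-2\beta)\ee$, and there is $\Psi\in C^2(\overline D)$, with $0<\Psi\le1$ in $D$ and $\Psi=0$ on $\partial D$, such that \eqref{eq:Psi} holds for all large $L$.
\end{lem}

\begin{proof}
Write $\Lambda=\Lambda(m\kappa)$. If $\alpha<2$, let $D$ be the open ball of center $X_0$ and radius $\beta/2$, and let $\Psi=(1-4|X-X_0|^2/\beta^2)^2$. Since $\Delta\Psi>0$ on $\partial D$, we have $\Delta\Psi\ge c-C\Psi$ in $D$. For small $\beta$ we have $V\le\Lambda+\eps/2$ in $D$. As $L^{-2}=o(L^{-\alpha})$, inequality \eqref{eq:Psi} follows.

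If $\alpha=2$, let $D$ contain a wide cylinder with axis $\ee$ over the interval $3\beta/2<s<1-3\beta/2$. When $\beta$ is small and the cylinder is wide enough, the principal Dirichlet eigenvalue of $-\Delta+V$ in $D$ is at most $\Lambda+\eps/2$, by the definition of $\Lambda$. Let $\Psi_0$ be the principal eigenfunction, with maximum $1$. Let $\Psi_1$ solve $-\Delta\Psi_1+V\Psi_1=1$ in $D$ and vanish on $\partial D$. By Hopf's lemma, $0\le\Psi_1\le C\Psi_0$. For small $c$, the function $\Psi=\Psi_0-c\Psi_1$ is positive in $D$ and
\[
\Delta\Psi+(\Lambda+\eps-V)\Psi\ge\frac\eps2\Psi_0-c(\Lambda+\eps)\Psi_1+c\ge c .\qedhere
\]
\end{proof}

\end{document}
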